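\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\mathbf w}
\newcommand{\vv}{\mathbf v}
\newcommand{\Hol}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\sU}{\mathsf U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Isom}{Isom}

\title[Growth and recurrence of linear cocycles]{Growth and recurrence of linear cocycles over hyperbolic systems}
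\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study arbitrary H\"older linear cocycles over a hyperbolic system with an equilibrium state, assuming neither fiber bunching nor irreducibility. We prove that the quasiconformal distortion has exactly four possible types of almost sure growth. In particular, if it is $o(n\log\log n)$ on a set of positive measure, then the cocycle preserves a H\"older conformal structure. This rate is optimal, and it gives a sharp smooth rigidity theorem for Anosov diffeomorphisms. We also solve the analogue for H\"older cocycles of Kesten's problem on recurrent groups: every recurrent cocycle is measurably cohomologous to an ergodic cocycle with values in a closed group of at most quadratic growth.
\end{abstract}
\maketitle

\section{Introduction}
Butler \cite{Bu} proved that a measurable conformal structure preserved by a H\"older linear cocycle over a hyperbolic system is H\"older continuous. Such a structure keeps the distortion of the cocycle bounded in probability. Two questions arise when no invariant structure is given. How slowly can the distortion grow without being bounded? And what can be said if the cocycle merely returns to a compact set infinitely often? We answer both by attaching a closed matrix group to the cocycle and comparing the cocycle with a random walk on that group.

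The first question has a geometric source. The \emph{distortion} of an invertible linear map $g$ is $\kappa(g)=\|g\|\|g^{-1}\|$. Uniformly bounded distortion characterizes constant curvature among negatively curved geodesic flows \cite{Yue,S05}, and forces volume-preserving Anosov diffeomorphisms to be algebraic \cite{Fang}. Butler's theorem replaces the uniform bound by a measurable conformal structure, which is how he settled Sullivan's conjecture on measurably irreducible geodesic flows. We show that a considerable amount of growth can be allowed.

\begin{thm}\label{geometric}
\begin{enumerate}[(a)]
\item Let $f$ be a $C^\infty$ volume-preserving Anosov diffeomorphism of a closed connected manifold with $\dim E^s,\dim E^u\ge2$. Suppose that $\kappa(Df^n|E^s_x)$ and $\kappa(Df^n|E^u_x)$ are $o(n\log\log n)$ for $x$ in a set of positive volume. Then, up to finite covers, $f$ is $C^\infty$ conjugate to a toral automorphism. This is false with $O(n\log\log n)$.
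\item Let $g^t$ be the geodesic flow of a closed connected negatively curved manifold $M$ with $\dim M\ge3$. Suppose that $\kappa(Dg^t|E^u_v)=o(t\log\log t)$ for $v$ in a set of positive measure for the equilibrium state of some H\"older potential. Then $M$ has constant curvature.
\end{enumerate}
\end{thm}

The second question belongs to the ergodic theory of group extensions. Throughout, $f\colon\Sigma\to\Sigma$ is an infinite transitive two-sided subshift of finite type, and $\mu$ is the equilibrium state of a H\"older potential. Let $G$ be a closed subgroup of $GL(d,\R)$. A map $A\colon\Sigma\to G$ generates the cocycle
\[
A^n(x)=A(f^{n-1}x)\cdots A(x),\qquad A^{-n}(x)=A^n(f^{-n}x)^{-1}\qquad(n\ge0),
\]
and the skew product $(x,g)\mapsto(fx,A(x)g)$ on $\Sigma\times G$, which preserves the product of $\mu$ and left Haar measure. We write $K_n(x)=\kappa(A^n(x))$.

\begin{defn}
The cocycle $A$ is \emph{ergodic in $G$} if this skew product is ergodic. It is \emph{recurrent} if, for $x$ in a set of positive measure, the sequence $(A^n(x))_{n\ge1}$ visits some compact subset of $G$ infinitely often.
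\end{defn}

Every amenable $G$ carries ergodic measurable cocycles \cite{GS}. H\"older continuity cuts the list down drastically. Say that $G$ has \emph{at most quadratic growth} if, for each compact $\Omega\subset G$, the Haar measure of $\Omega^n$ is $O(n^2)$.

\begin{thm}\label{extensions}
If some H\"older cocycle $A\colon\Sigma\to G$ is ergodic in $G$, then $G$ has at most quadratic growth.
\end{thm}

For independent increments, deciding which groups carry recurrent walks is Kesten's problem. Quadratic growth was shown to be the answer by Varopoulos for finitely generated groups (see \cite{VSC}), by Baldi \cite{Ba} for connected Lie groups, and by Guivarc'h and Raja \cite{GR} for closed linear groups. Over hyperbolic systems, compact extensions were analyzed by Brin \cite{Br}, and abelian ones by Rees \cite{Re} and Guivarc'h \cite{Gu}. Their work includes ergodic extensions by $\Z^2$ and $\R^2$, so the exponent two cannot be lowered. For a general matrix group there is a new difficulty. A H\"older cocycle depends slightly on remote coordinates, and matrix multiplication can magnify this dependence without limit.

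Theorems \ref{geometric} and \ref{extensions} follow from our two main theorems.

\begin{thm}\label{growth}
Let $A\colon\Sigma\to GL(d,\R)$ be H\"older continuous. Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $A$ preserves a H\"older conformal structure, and $\sup_{x,n}K_n(x)<\infty$.
\item For $\mu$-a.e.\ $x$,
\[
\limsup_{n\to\infty}\frac{K_n(x)}{n\log\log n}>0\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{\log K_n(x)}{\log n}<\infty.
\]
\item For $\mu$-a.e.\ $x$,
\[
0<\limsup_{n\to\infty}\frac{\log K_n(x)}{\sqrt{n\log\log n}}<\infty.
\]
\item For $\mu$-a.e.\ $x$, $\frac1n\log K_n(x)$ converges to a positive constant.
\end{enumerate}
In particular (i) holds as soon as $K_n(x)=o(n\log\log n)$ on a set of positive measure.
\end{thm}

All four cases occur. Over the symmetric Bernoulli shift on $\{-1,1\}^\Z$, the cocycles $\left(\begin{smallmatrix}1&x_0\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(e^{x_0},e^{-x_0})$ are of types (ii) and (iii). The first has $K_n=O(n\log\log n)$ a.e., so the last assertion is optimal.

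\begin{thm}\label{recurrence}
Let $A\colon\Sigma\to G$ be H\"older continuous and recurrent. There are a closed subgroup $G_0\subseteq G$ and a measurable map $P\colon\Sigma\to G$ such that:
\begin{enumerate}[(a)]
\item the cocycle $P(fx)^{-1}A(x)P(x)$ takes values in $G_0$ a.e., and is ergodic in $G_0$;
\item a closed subgroup of finite index in $G_0$ acts properly by isometries on the Euclidean plane. In particular $G_0$ has at most quadratic growth.
\end{enumerate}
\end{thm}

Part (a) says that $A$ is regular in the sense of Schmidt \cite{Sch}. It identifies the ergodic components of the skew product with the level sets of $(x,g)\mapsto G_0P(x)^{-1}g$. A cocycle that is not recurrent has a totally dissipative skew product. So the theorem describes the ergodic decomposition of every H\"older linear extension of $(f,\mu)$.

Most earlier work on cocycles with a single Lyapunov exponent assumes \emph{fiber bunching}, meaning that $K_n$ grows uniformly at a small exponential rate. Under this hypothesis Kalinin and Sadovskaya \cite{KS} proved a continuous form of Zimmer's amenable reduction. They also obtained a polynomial upper bound for $K_n$ when every periodic orbit has a single exponent. Without fiber bunching, the closest results are those of Butler \cite{Bu} and DeWitt \cite{DW}, which start from a given measurable reduction to a conformal group or to a Zimmer block, such as a unipotent group. We know of no earlier universal lower bound for the almost sure growth of a nonconformal H\"older cocycle.

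We should state the limits of our results. Butler allows any fully supported ergodic measure with local product structure, whereas we need an equilibrium state. His theorem is used, not reproved, in the last step of case (i). The map $P$ in Theorem \ref{recurrence} is only shown to be measurable. Finally, Theorem \ref{geometric}(b) does not decide whether equality of the positive Lyapunov exponents already forces constant curvature.

\section{Reduction to Theorems \ref{growth} and \ref{recurrence}}

\begin{proof}[Proof of Theorem \ref{extensions}]
An invertible ergodic transformation of a nonatomic measure space is conservative, so $A$ is recurrent. Take $P$ and $G_0$ from Theorem \ref{recurrence}. The map $(x,g)\mapsto G_0P(x)^{-1}g\in G_0\backslash G$ is invariant, hence a.e.\ constant. Thus a coset of $G_0$ is conull in $G$, and $G_0=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
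Choose a Markov partition, or a Markov family of sections, whose elements are so small that the stable and unstable bundles are trivial over each. As in \cite[Section 2]{Bu}, the derivative on either bundle becomes a H\"older cocycle over a transitive subshift of finite type. The given measure becomes the equilibrium state of a H\"older potential \cite{Bow,BR}. Return times are bounded above and below, so $K_n=o(n\log\log n)$ on a set of positive measure. By Theorem \ref{growth} the distortion is uniformly bounded.

A negatively curved geodesic flow with uniformly bounded distortion on $E^u$ has constant curvature when $\dim M\ge3$ \cite{Yue,S05}, which gives (b). A $C^\infty$ volume-preserving Anosov diffeomorphism with uniformly bounded distortion on $E^s$ and $E^u$, both of dimension at least two, is $C^\infty$ conjugate to a toral automorphism up to finite covers \cite[Corollary 1]{Fang}. This gives the first assertion of (a).

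For the second we use an example of the type introduced by de la Llave \cite{dlL}. Let $L$ be a hyperbolic automorphism of $\mathbb T^2$ with $Lv=\lambda v$, $v\neq0$ and $\lambda>1$. Let $\varphi\colon\mathbb T^2\to\R$ be smooth and $C^1$ small, with $\varphi(0)=0$ and $\partial_v\varphi(0)\ne0$. Then $f(x,y)=(Lx,Ly+\varphi(x)v)$ is Anosov and preserves volume. Its unstable bundle is spanned by $(v,0)$ and $(0,v)$, and in this basis
\[
Df^n|E^u=\lambda^n\begin{pmatrix}1&0\\ \lambda^{-1}\sum_{j<n}\partial_v\varphi(L^jx)&1\end{pmatrix}.
\]
Since $\partial_v\varphi$ has mean zero, the law of the iterated logarithm makes the distortion $O(n\log\log n)$ a.e. It is unbounded at the fixed point $0$. On $E^s\cong T\mathbb T^4/E^u$ it is bounded. The distortion of the powers of a single matrix is either bounded or at least $cn^2$, so no finite cover of $f$ is $C^1$ conjugate to an automorphism.
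\end{proof}

\section{Definitions and Reductions}

\subsection{Definitions}
For $\tau>0$ let $\rho(x,y)=\exp(-\tau\min\{|n|:x_n\ne y_n\})$. We put $a_n=\sqrt{n\log\log n}$ for $n\ge3$. The letters $C$ and $c$ denote positive constants that may change from line to line. We use two standard properties of $\mu$ when $f$ is mixing \cite{Bow,Yo}.
\begin{enumerate}
\item[(G1)] On each cylinder $\{x_0=i\}$, the measure $\mu$ has a positive H\"older density with respect to the product of its marginals on $(x_n)_{n<0}$ and $(x_n)_{n\ge0}$. Prefixing an admissible word to a set of futures of positive measure gives a set of positive measure.
\item[(G2)] Let $N\ge1$, $\e>0$, and let $\varphi$ be H\"older. The probability that the $n$th Birkhoff average of $\varphi$ under $f^N$ differs from $\int\varphi\,d\mu$ by more than $\e$ decays exponentially in $n$.
\end{enumerate}

We also need the following three theorems.

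\begin{thm}[Butler \cite{Bu}]\label{butler}
A $\mu$-measurable conformal structure invariant under a H\"older cocycle agrees a.e.\ with an invariant H\"older conformal structure.
\end{thm}

\begin{thm}[Ledrappier \cite{Le}]\label{ledrappier}
Let $B$ be a linear cocycle over a probability-preserving map $\sigma$ of a Lebesgue space. Suppose that $\log\|B^{\pm1}\|$ is integrable and that all Lyapunov exponents are equal. Let $(\eta_x)$ be an equivariant measurable family of probability measures on projective space, indexed by the natural extension of $\sigma$. Then $\eta_x$ depends a.e.\ only on the projection of $x$ to the original space.
\end{thm}

\begin{thm}[{Moore \cite{Mo}; see \cite[Section 3.2]{Zi}}]\label{moore}
The stabilizer in $GL(d,\R)$ of a probability measure on the variety of full flags is an amenable real algebraic group.
\end{thm}

An amenable real algebraic group $S\subseteq GL(d,\R)$ has a Levi decomposition $S=\sL\ltimes\sU$, where $\sU$ is unipotent and $\sL$ is reductive with compact semisimple part. Choose an inner product for which $\sL$ is closed under transposition. The Cartan decomposition then reads
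\begin{equation}\label{levi}
\sL=\sK\ltimes\exp\fa ,
\end{equation}
where $\sK\subseteq O(d)$ and $\fa$ is a space of symmetric matrices, central in the Lie algebra of $\sL$. The iterated fixed spaces of $\sU$ form an $S$-invariant flag. Taking orthogonal complements gives a decomposition $\R^d=E_1\oplus\dots\oplus E_r$ in which $\sL$ is block diagonal and $\sU\subseteq I+\fn_1$. Here $\fn_j$ consists of the matrices whose nonzero blocks lie at least $j$ steps above the diagonal, so $\fn_r=0$.

\subsection{Reductions}\label{reductions}
If $f$ has period $q$, its first return map to a cyclic class is $f^q$, which is mixing. Both main theorems pass from this return map to $f$. We therefore assume that $f$ is mixing. We choose $\tau$ so that $A$ is Lipschitz for $\rho$.

A cocycle over an ergodic probability-preserving base is recurrent if and only if its skew product is conservative. Indeed, right translations commute with the skew product, so the dissipative part is a union of fibers, and it is null or conull by ergodicity. If it is conull, almost every orbit visits each set of finite measure finitely often, and $A^n(x)$ leaves every compact set.

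The limit of $\frac1n\log K_n$ exists a.e.\ and is constant. If it is positive, we are in case (iv) and $A$ is not recurrent. So we assume from now on that
\begin{equation}\label{zero}
\lim_{n\to\infty}\frac1n\int\log K_n\,d\mu=0 .
\end{equation}
In proving Theorem \ref{growth} we may also rescale $A$ so that $|\det A|=1$.

\section{Proof of the Main Theorems}

We first induce on a horseshoe with infinitely many branches, on which $A$ has uniform holonomies. The holonomies turn the induced cocycle into a product of matrices driven by a Markov chain, and these matrices generate an amenable closed group $H$. Next we show that in any isometric action of $H$ on a Euclidean space, either $H$ has a fixed point or the product escapes at the rate $a_n$. This gives Theorem \ref{growth}. In the recurrent case we show that the induced cocycle is ergodic in $H$. We then transfer recurrence, with a logarithmic loss, to random walks on a dense subgroup of $H$. The loss turns out to be harmless.

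\subsection{A horseshoe with infinitely many branches}
The construction is a locally constant version of the sets $\mathcal D(N,\theta)$ of Viana \cite{Vi}, which are also central in \cite{Bu}. It is modeled on regeneration times for random walks \cite{SZ}.

Put $\theta=\tau/4$. Fix a symbol, say $1$, and let $p=\mu\{x_0=1\}$. For $N\ge1$ let $\ell(x)$ be the supremum of $\log K_N$ on the cylinder determined by $x_0,\dots,x_{N-1}$. For fixed $M$,
\[
\log K_N\le\sum_{0\le j<\lfloor N/M\rfloor}\log K_M\circ f^{jM}+C_M ,
\]
and the oscillation of the right side on such a cylinder is bounded independently of $N$. By \eqref{zero} we can therefore fix $N$ with $\int\ell\,d\mu<p\theta N/40$.

Let $T=f^N$ and $\ell_j=\ell(T^jx)$. An interval $J\subset\Z$ is \emph{heavy} for $x$ if $\sum_{j\in J}\ell_j>\theta N|J|$. An integer $t$ is a \emph{cut} of $x$ if $x_{tN}=1$ and no interval of the form $[t,t+k)$ or $[t-k,t)$ is heavy.

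\begin{lem}\label{cuts}
The measure of the set of points with no cut in $[1,n]$ is at most $Ce^{-cn}$.
\end{lem}

\begin{proof}
By (G2), the following hold off a set of exponentially small measure.
\begin{itemize}
\item At least $pn/2$ integers $t\in[1,n]$ have $x_{tN}=1$.
\item $\sum_{-n\le j<2n}\ell_j\le p\theta Nn/10$.
\item No interval $[t,t+k)$ or $[t-k,t)$ with $t\in[1,n]$ and $k\ge n$ is heavy.
\end{itemize}
The union of the heavy subintervals of $[-n,2n)$ has a subcover of multiplicity at most two, so it contains at most $pn/5$ integers. If $t\in[1,n]$ has $x_{tN}=1$ and is not a cut, then $t$ or $t-1$ lies in this union. There are at most $2pn/5<pn/2$ such $t$.
\end{proof}

Let $Y$ be the set of points with a cut at $0$ and infinitely many cuts in both directions. By Lemma \ref{cuts} and Poincar\'e recurrence, $\mu(Y)>0$. Let $F$ be the first return map of $T$ to $Y$, and let $\nu$ be the normalized restriction of $\mu$. Then $(F,\nu)$ is ergodic. By the definition of a cut,
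\begin{equation}\label{bunched}
K_n(x)\le Ce^{\theta|n|}\qquad(x\in Y,\ n\in\Z).
\end{equation}

Let $\cW$ be the set of words that occur between consecutive cuts, and let $|w|$ be the number of symbols in $w$. We claim that every bi-infinite concatenation of words of $\cW$ lies in $\Sigma$, and that its cuts are exactly the junctions. It is admissible because each word starts with $1$ and may be followed by $1$. No initial or final segment of a word is heavy, so the junctions are cuts. Finally, if a heavy interval starts or ends at an interior position of a word, then its part inside the word is heavy. Hence the failure of an interior position to be a cut is a property of the word alone.

Thus $Y=X^-\times X^+$, where $X^-$ is the space of pasts $\xi=\cdots w_{-2}w_{-1}$ and $X^+$ is the space of futures $y=w_0w_1\cdots$. In these coordinates $F(\xi,wy)=(\xi w,y)$. On $X^\pm$ we use the metric $\dist=\beta^s$, where $s$ is the number of common words counted from the origin. We fix $\beta<1$ so close to $1$ that the finitely many $\rho$-H\"older functions used below are Lipschitz for $\dist$.

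Let $\nu^\pm$ be the marginals of $\nu$. By (G1) they have full support, and $\nu$ has conditional measures $\nu_\xi$ on $X^+$, defined for all $\xi$, such that
\begin{equation}\label{gibbs}
\Big|\log\frac{d\nu_{\xi'}}{d\nu_\xi}\Big|\le C\dist(\xi,\xi'),\qquad C^{-1}\le\frac{d\nu_\xi}{d\nu^+}\le C .
\end{equation}
For $\w\in\cW^n$ let $p_\w(\xi)=\nu_\xi(\w X^+)$. Invariance of $\nu$ and continuity give $p_{\w\vv}(\xi)=p_\w(\xi)p_\vv(\xi\w)$. So $\xi_n=\xi w_0\cdots w_{n-1}$ is a Markov chain with stationary measure $\nu^-$. By Lemma \ref{cuts} and \eqref{gibbs},
\begin{equation}\label{tails}
\nu_\xi\{|w_0|>n\}\le Ce^{-cn}\qquad\text{for all }\xi .
\end{equation}

\subsection{The holonomy group}
If $x,x'\in Y$ have the same future, respectively the same past, set
\[
\Hol^s_{xx'}=\lim_{n\to\infty}A^n(x')^{-1}A^n(x),\qquad \Hol^u_{xx'}=\lim_{n\to\infty}A^{-n}(x')^{-1}A^{-n}(x).
\]
In the first limit the ratio $\det A^n(x)/\det A^n(x')$ is bounded. By \eqref{bunched}, consecutive terms therefore differ by at most
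\[
Ce^{-\tau n}\|A^n(x')^{-1}\|\|A^n(x)\|\le Ce^{-\tau n}K_n(x)K_n(x')\le Ce^{-\tau n/2}.
\]
The $n$th term is $e^{Cn}$-Lipschitz in $(x,x')$, so the limit is bounded and jointly H\"older. The same holds for $\Hol^u$. The holonomies lie in $G$, compose in the obvious way, and commute with the induced cocycle $\hat A(x)=A^{|w_0|}(x)$.

Fix $(\xi^0,y^0)\in Y$ and define
\begin{align*}
Q^-(\xi,y)&=\Hol^u_{(\xi,y^0)(\xi,y)}\Hol^s_{(\xi^0,y^0)(\xi,y^0)},\\
Q^+(\xi,y)&=\Hol^s_{(\xi^0,y)(\xi,y)}\Hol^u_{(\xi^0,y^0)(\xi^0,y)},
\end{align*}
and $D=(Q^-)^{-1}Q^+$. These maps and their inverses are bounded and Lipschitz, and $D(\xi,y^0)=I$. The frame $Q^-$ is invariant under unstable holonomy. Hence for $x=(\xi,wy)$ the matrix
\[
B(\xi w):=Q^-(Fx)^{-1}\hat A(x)Q^-(x)
\]
does not depend on $y$. Likewise $Q^+(Fx)^{-1}\hat A(x)Q^+(x)$ depends only on the future of $x$. For $\w=w_0\cdots w_{n-1}$ put $B_\w(\xi)=B(\xi_n)\cdots B(\xi_1)$. We write $B^n$ for this product viewed as a random variable on $Y$.

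In the frame $Q^-$, the stable holonomy from $(\xi',y)$ to $(\xi,y)$ is
\[
U_y(\xi,\xi')=D(\xi,y)D(\xi',y)^{-1}.
\]
These matrices lie in a fixed compact subset of $G$, and
\begin{equation}\label{Ubounds}
\begin{gathered}
U_{y^0}(\xi,\xi')=I,\qquad \|U_y(\xi,\xi')-I\|\le C\dist(\xi,\xi'),\\
\|U_y(\xi,\xi')-U_{y'}(\xi,\xi')\|\le C\dist(y,y').
\end{gathered}
\end{equation}
Commuting the holonomy with the cocycle gives
\[
B_\w(\xi)U_{\w y}(\xi,\xi')=U_y(\xi\w,\xi'\w)B_\w(\xi').
\]
With $y=y^0$ this becomes the basic identity
\begin{equation}\label{basic}
B_\w(\xi')=B_\w(\xi)\,U_{\w y^0}(\xi,\xi').
\end{equation}

\begin{defn}
The \emph{holonomy group} $H$ is the closed subgroup of $G$ generated by $B(X^-)$.
\end{defn}

This is a noncompact analogue of Brin's transitivity group \cite{Br}. By \eqref{basic} and continuity, $H$ contains every $U_y(\xi,\xi')$. Being a closed subgroup, $H$ is a Lie group. So every continuous homomorphism from $H$ to a matrix group is smooth, and \eqref{Ubounds} and \eqref{basic} remain true after it is applied.

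\begin{lem}\label{constant}
Let $G$ act continuously on a separable metrizable space $Z$. Suppose that $\varphi^\pm\colon X^\pm\to Z$ are measurable and $\varphi^-(\xi)=D(\xi,y)\varphi^+(y)$ for $\nu$-a.e.\ $(\xi,y)$. Then $\varphi^-$ is a.e.\ constant.
\end{lem}

\begin{proof}
The measure $\nu$ is equivalent to $\nu^-\times\nu^+$. Fixing a typical $y$, and then a typical $\xi$, shows that both maps have continuous versions. For these the identity holds everywhere. Now take $y=y^0$.
\end{proof}

The next proof is the usual application of the invariance principle; compare \cite{Vi,KS}.

\begin{prop}\label{amenable}
The Zariski closure $S$ of $H$ is amenable.
\end{prop}

\begin{proof}
The flag variety is compact, so it carries an $\hat A$-equivariant measurable family of probability measures $(\eta_x)_{x\in Y}$. It embeds equivariantly in the projective space of $\bigotimes_k\Lambda^k\R^d$. By \eqref{zero} and \eqref{tails}, the cocycle $\hat A$ is log-integrable and has a single Lyapunov exponent in this representation. Apply Theorem \ref{ledrappier} to $F$ in the frame $Q^+$ and to $F^{-1}$ in the frame $Q^-$. It shows that $Q^+(x)^{-1}\eta_x$ depends only on the future of $x$, and $Q^-(x)^{-1}\eta_x$ only on its past. By Lemma \ref{constant} the latter is a constant measure $\eta$. Equivariance gives $B(\xi)\eta=\eta$ for a.e.\ $\xi$, hence for all $\xi$. So $H$ fixes $\eta$, and Theorem \ref{moore} applies.
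\end{proof}

\subsection{Isometric actions}
The entries of $B$ may be exponentially large in $|w|$ and need not be square integrable. We therefore need a lower bound of iterated logarithm type that tolerates infinite variance.

\begin{lem}\label{martingale}
Let $M_n=m_1+\dots+m_n$ be a real martingale for a filtration $(\cF_n)$. Suppose that $\PP(|m_j|>z\mid\cF_{j-1})\le Cz^{-2}\log\log z$ for all $j$ and all $z\ge z_0$. Put $q_j=\E(\min(m_j^2,1)\mid\cF_{j-1})$. Then $\limsup|M_n|/a_n>0$ almost surely on the event that $\frac1n\sum_{j\le n}q_j$ has a positive limit.
\end{lem}

\begin{proof}
Fix $\e>0$ and put $\lambda=24/\e$ and $\delta=(7\lambda)^{-1/2}$. For large $n=2^k$ let $R=\delta a_n$ and $t=\lambda R/n$. Then $t\le1\le R$ and $7tR=\log\log n$. Write $M'_j=M_j-M_n$, and let $E_k$ be the event that
\[
\max_{n<j\le2n}|M'_j|>R\qquad\text{or}\qquad\sum_{n<j\le2n}q_j<\e n .
\]
We claim that $\PP(E_k\mid\cF_n)\ge1/\log n$ for large $k$. Granting this, infinitely many $E_k$ occur by the conditional Borel--Cantelli lemma. Where the limit of the averages exceeds $\e$, the second alternative occurs only finitely often, and the lemma follows.

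In proving the claim we condition on $\cF_n$ throughout. Let $\Phi$ be the convex $C^1$ function equal to $\cosh(tx)$ on $[-2R,2R]$ and affine on each complementary half-line. For $|x|\le R$ we have $\Phi''\ge t^2\Phi(x)/e$ on $[x-1,x+1]$. Hence, for all $z\in\R$,
\[
\Phi(x+z)\ge\Phi(x)+\Phi'(x)z+\tfrac16t^2\Phi(x)\min(z^2,1).
\]
Let $\sigma$ be the first $j\in(n,2n]$ with $|M'_j|>R$, or $2n$ if there is none. The process $\Phi(M'_j)\prod_{n<i\le j}(1+t^2q_i/6)^{-1}$, stopped at $\sigma$, is a submartingale starting at $1$. Off $E_k$ its final value is at most
\[
\exp(tR-\e t^2n/12)=e^{-tR}\le\tfrac12 .
\]
Therefore $\E(\Phi(M'_\sigma)1_{E_k})\ge\frac12$.

Let $W=\max_{n<j\le2n}|m_j|1_{\{|m_j|>R\}}$. Then $\Phi(M'_\sigma)\le e^{2tR}(1+tW)$. The tail bound gives
\[
\E W^{3/2}\le CnR^{-1/2}\log\log R\le C_\e R^{3/2}.
\]
By H\"older's inequality, $\frac12\le e^{2tR}(1+C_\e tR)\PP(E_k)^{1/3}$. Since $tR\to\infty$, we get $\PP(E_k)\ge e^{-7tR}=1/\log n$ for large $k$.
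\end{proof}

\begin{prop}\label{isometric}
Let $V$ be a Euclidean space and $\pi\colon H\to\Isom(V)$ a continuous homomorphism. Put $Z_n=\pi(B^n)0$.
\begin{enumerate}[(a)]
\item If $\pi(H)$ has no fixed point, then $\limsup|Z_n|/a_n>0$ a.e.
\item If $|\pi(B(\xi w))0|\le C|w|$ for all $\xi,w$ and $Z_n=o(n)$ a.e., then $Z_n=O(a_n)$ a.e.
\end{enumerate}
\end{prop}

\begin{proof}
The function $\limsup|Z_n|/a_n$ is $F$-invariant, so in (a) it is enough to show that it is positive with positive probability. Write $\pi(B(\xi))v=k(\xi)v+b(\xi)$ with $k(\xi)\in O(V)$. By \eqref{Ubounds} and \eqref{basic},
\begin{equation}\label{lipschitz}
\|k(\xi w)-k(\xi'w)\|+|b(\xi w)-b(\xi'w)|\le C\dist(\xi,\xi'),
\end{equation}
with $C$ independent of $w$. Let $z(w)=\sup_\xi|b(\xi w)|$.

Suppose first that $\sum_n\nu\{z(w_0)>a_n\}=\infty$. By \eqref{tails} this does not happen in (b). By \eqref{gibbs} and the conditional Borel--Cantelli lemma, $|b(\xi_n)|>a_n-C$ infinitely often. Since $|b(\xi_n)|\le|Z_n|+|Z_{n-1}|$, we obtain (a).

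Suppose now that the series converges. Its terms decrease, so they are $O(1/n)$, and
\begin{equation}\label{ztail}
\nu\{z(w_0)>s\}\le Cs^{-2}\log\log s\qquad\text{for large }s .
\end{equation}
We use Gordin's martingale decomposition \cite{Go}. On bounded Lipschitz maps $u\colon X^-\to V$ consider
\[
\cL u(\xi)=\sum_{w\in\cW}p_w(\xi)k(\xi w)^{-1}u(\xi w).
\]
By \eqref{gibbs} and \eqref{basic}, the coefficient of $u(\xi\w)$ in $\cL^nu(\xi)$ has Lipschitz norm at most $C\nu^-(X^-\w)$. The set $X^-\w$ has diameter at most $\beta^n$. Hence
\[
\|\cL^nu\|_{\mathrm{Lip}}\le C\beta^n\|u\|_{\mathrm{Lip}}+C\|u\|_{L^1(\nu^-)},
\]
where the Lipschitz norm includes the supremum norm. The Lipschitz unit ball is compact in $L^1(\nu^-)$, where $\cL$ is a contraction. By the theorem of Ionescu Tulcea and Marinescu \cite{ITM}, $\cL$ is quasi-compact. It is also power bounded, so the Lipschitz space is $\ker(I-\cL)\oplus\operatorname{im}(I-\cL)$.

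By \eqref{lipschitz} and \eqref{ztail}, $\cL b$ is bounded and Lipschitz. Write $\cL b=u_0-u_1+\cL u_1$ with $\cL u_0=u_0$. The integral of $\sum_wp_w(\xi)|k(\xi w)^{-1}u_0(\xi w)-u_0(\xi)|^2$ equals $2\|u_0\|_2^2-2\langle\cL u_0,u_0\rangle=0$. Thus $u_0(\xi w)=k(\xi w)u_0(\xi)$. The function
\[
\zeta(\xi w)=b(\xi w)-u_0(\xi w)-u_1(\xi w)+k(\xi w)u_1(\xi)
\]
satisfies $\cL\zeta=0$. With $k_n=k(\xi_n)\cdots k(\xi_1)$ we get
\begin{equation}\label{decomposition}
k_n^{-1}Z_n=\sum_{j=1}^nk_j^{-1}b(\xi_j)=nu_0(\xi)+M_n+O(1),
\end{equation}
where $M_n=\sum_{j\le n}k_j^{-1}\zeta(\xi_j)$ is a martingale. Its increments are bounded in $L^{3/2}$, so $M_n=o(n)$ a.e.

In (b) this forces $u_0=0$. By \eqref{tails}, each coordinate $m_j$ of the $j$th increment satisfies $\E(e^{tm_j}\mid\xi_{j-1})\le e^{Ct^2}$ for small $|t|$. Doob's inequality at the times $2^i$ and the Borel--Cantelli lemma give $M_n=O(a_n)$. This proves (b).

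For (a) there are three cases. If $u_0\ne0$, then \eqref{decomposition} gives linear growth with positive probability.

If $u_0=0$ and $\zeta\ne0$, choose $\omega\in O(V)$ independently according to Haar measure. Then $(\xi_j,k_j\omega)$ is a stationary Markov chain. The first coordinate of $\omega^{-1}M_n$ satisfies the hypothesis of Lemma \ref{martingale}, by \eqref{gibbs} and \eqref{ztail}. Its sequence $(q_j)$ is bounded and stationary with positive mean. So the averages of $(q_j)$ have a positive limit with positive probability, and (a) follows.

If $u_0=0$ and $\zeta=0$, then $\pi(B_\w(\xi))u_1(\xi)=u_1(\xi\w)$ for all $\xi$ and $\w$. By \eqref{basic},
\[
|u_1(\xi)-\pi(U_{\w y^0}(\xi,\xi'))u_1(\xi')|=|u_1(\xi\w)-u_1(\xi'\w)| .
\]
Let $\w$ run through the prefixes of $y^0$. The right side tends to $0$ and $U_{\w y^0}(\xi,\xi')\to I$. So $u_1$ is constant, and its value is a fixed point of $\pi(H)$. This case is therefore excluded.
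\end{proof}

\subsection{Growth of the distortion}

\begin{proof}[Proof of Theorem \ref{growth}]
The four alternatives are mutually exclusive. We assume \eqref{zero} and $|\det A|=1$. Almost every point enters $Y$, and the $n$th return time is asymptotic to a constant multiple of $n$. At that time the distortion is comparable to $\kappa(B^n)$. By \eqref{tails}, $\max_{j\le n}|w_j|=O(\log n)$ a.e., so between returns the distortion changes by a factor $n^{O(1)}$. It therefore suffices to prove the estimates in (ii) and (iii) for $\kappa(B^n)$.

Decompose the Zariski closure $S$ of $H$ as in \eqref{levi}. If $g\in S$ has block diagonal part $e^ak$, let $\pi_0(g)$ be the isometry $v\mapsto kvk^{-1}+a$ of $\fa$. This defines a homomorphism. The elements of $\fa$ are symmetric and traceless, so
\begin{equation}\label{lower}
\log\kappa(g)\ge\log\kappa(e^a)\ge c\,|\pi_0(g)0| .
\end{equation}
Let $Z_n=\pi_0(B^n)0$. Write each factor of $B^n$ as a block diagonal matrix plus an element of $\fn_1$, and expand. A nonzero term has fewer than $d$ factors from $\fn_1$, each of norm $n^{O(1)}$ a.e. The product of the block diagonal factors with indices in $(i,j]$ has norm at most $e^{C(|Z_i|+|Z_j|)}$. Since $\kappa(g)\le\|g\|^d$, we obtain a.e.
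\begin{equation}\label{upper}
\log\kappa(B^n)=O\big(\log n+\max_{j\le n}|Z_j|\big).
\end{equation}

Suppose that $\pi_0(H)$ has no fixed point. By \eqref{lower}, \eqref{bunched} and \eqref{zero}, both parts of Proposition \ref{isometric} apply. Together with \eqref{lower} and \eqref{upper} they give (iii).

Suppose that $\pi_0(H)$ has a fixed point. Then $Z_n$ is bounded, and \eqref{upper} gives the upper bound in (ii). Moreover, a conjugate of $H$ by an element of $\exp\fa$ lies in $\sK\ltimes(I+\fn_1)$. Let $j\le r$ be the largest integer such that some conjugate of $H$ lies in $\sK\ltimes(I+\fn_j)$. We identify $H$ with this conjugate, which changes $\kappa$ by a bounded factor.

If $j<r$, let $g=(I+X)k$ act on $\fn_j/\fn_{j+1}$ by the isometry
\[
\pi_j(g)v=kvk^{-1}+X .
\]
This is an action because $\fn_j\fn_j\subseteq\fn_{j+1}$. If $H$ fixed the class of some $v\in\fn_j$, then $(I+v)^{-1}H(I+v)$ would lie in $\sK\ltimes(I+\fn_{j+1})$, contrary to the choice of $j$. So Proposition \ref{isometric}(a) applies. We have $\|g\|\ge c|\pi_j(g)0|$ and $|\pi_j(g^{-1})0|=|\pi_j(g)0|$, whence
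\[
\kappa(g)\ge c\,|\pi_j(g)0|^2 .
\]
This gives the lower bound in (ii).

If $j=r$, then $H$ preserves an inner product. Transport it by $Q^-$ over $Y$, and then by $A^N$ along $T$-orbits. The result is a measurable conformal structure $\eta$ invariant under $A^N$. Pull back $\eta_{f^ix}$ to $x$ by $A^i(x)$, for $0\le i<N$. These structures form an $A$-equivariant finite subset of the nonpositively curved space of conformal structures. Its circumcenter is a measurable $A$-invariant conformal structure. Theorem \ref{butler} now gives (i).
\end{proof}

\subsection{Ergodicity}
For the rest of the paper $A$ is recurrent, and we do not normalize its determinant. Conservativity passes to powers and to first return maps. So the skew product of $B$ on $Y\times G$ is conservative.

\begin{prop}\label{ergodic}
The cocycle $B$ over $F$ is ergodic in $H$.
\end{prop}

\begin{proof}
Let $\Phi$ be a bounded invariant function on $Y\times G$, and put
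\[
\varphi^-(\xi,h)=\int\Phi(\xi,y,h)\,d\nu_\xi(y).
\]
By invariance and the Markov property, $\varphi^-(\xi_n,B^nh)$ is the conditional expectation of $\Phi$ given $(\xi_n,h)$. So it converges to $\Phi$ a.e. By conservativity, it also accumulates a.e.\ at $\varphi^-(\xi,h)$. Hence $\Phi=\varphi^-$.

The same argument for $F^{-1}$ in the frame $Q^+$ gives $\Phi=\varphi^+(y,D(\xi,y)^{-1}h)$. Apply Lemma \ref{constant} to the action of $G$ by left translations on a ball of $L^\infty(G)$ with the weak-$*$ topology. It shows that $\Phi$ is a function of $h$ alone. This function is fixed by $B(\xi)$ for a.e.\ $\xi$, and therefore by $H$.

An invariant function on $Y\times H$ extends to one on $Y\times G$ by means of a Borel section of $G\to H\backslash G$. So it is constant.
\end{proof}

\subsection{Comparison with random walks}
Fix a continuous homomorphism $\pi\colon H\to G'=GL(d',\R)$, and let $dh$ be Haar measure on the unimodular group $G'$. Define
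\[
L(h)=\log(e+\|h\|+\|h^{-1}\|),\qquad \|\varphi\|_*^2=\int_{G'}|\varphi(h)|^2L(h)^{-4}\,dh .
\]
Each left translation is a bounded operator for $\|\cdot\|_*$. For $s\in H$ put $\nabla_s\varphi(h)=\varphi(\pi(s)h)-\varphi(h)$.

Without the weight $L^{-4}$, the next statement would be the Dirichlet criterion for recurrence of symmetric random walks. The weight pays for the time that the chain needs to forget its past.

\begin{prop}\label{comparison}
There are a dense subgroup $\Lambda\subseteq H$, a compact set $\Omega_0\subset G'$, and functions $\varphi_i\in L^2(G')$ such that
\[
\inf_i\int_{\Omega_0}\varphi_i\,dh>0\qquad\text{and}\qquad\lim_{i\to\infty}\|\nabla_s\varphi_i\|_*=0\quad\text{for every }s\in\Lambda .
\]
\end{prop}

\begin{proof}
We omit $\pi$ when an element of $H$ is used as an element of $G'$. On $L^2(X^-\times G')$ consider the contraction
\[
\mathcal Pu(\xi,h)=\sum_wp_w(\xi)u(\xi w,B(\xi w)h),
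\]
and put $\mathcal R_t=\sum_{n\ge0}t^n\mathcal P^n$ for $\frac12<t<1$. Fix a nonzero Lipschitz function $\psi\ge0$ on $G'$ with compact support. Let $I_t=\langle\mathcal R_t\psi,\psi\rangle$ and $u_t=\mathcal R_t\psi/I_t$. The cocycle $\pi(B)$ is recurrent, so its skew product is conservative by Section \ref{reductions}. Hence $I_t\to\infty$ as $t\to1$. From $(I-t\mathcal P)u_t=\psi/I_t$ we get
\begin{equation}\label{energy}
\begin{split}
\mathcal E_t&:=\iint\sum_wp_w(\xi)\,|u_t(\xi w,B(\xi w)h)-u_t(\xi,h)|^2\,d\nu^-dh\\
&=2\langle(I-\mathcal P)u_t,u_t\rangle\le4/I_t\longrightarrow0 .
\end{split}
\end{equation}

\emph{Step 1: uniform bounds.} We show that for each compact $\Omega$, and for a suitable compact $\Omega_0$,
\begin{equation}\label{potential}
\mathcal R_t1_\Omega(\xi,h)\le C_\Omega I_t,\qquad\int_{\Omega_0}u_t(\xi,h)\,dh\ge c,
\end{equation}
for all $t$, $\xi$ and $h$. In particular the functions $u_t$ are uniformly bounded.

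Let $\gamma_t(\xi,\Omega)=\sum_nt^n\nu_\xi\{B^n\in\Omega\}$. By \eqref{gibbs} and \eqref{basic}, for each compact $\Omega$ there is a compact $\Omega'$ with
\begin{equation}\label{harnack}
\gamma_t(\xi,\Omega)\le C\gamma_t(\xi',\Omega')\qquad\text{for all }\xi,\xi',t .
\end{equation}
Integrating in $\xi'$ shows that $\gamma_t(\xi,\Omega)\le C\langle\mathcal R_t1_{\Omega''},1_{\Omega''}\rangle$ for a larger compact set $\Omega''$. The quadratic form $\langle\mathcal R_t\cdot,\cdot\rangle$ is nonnegative because $\mathcal P$ is a contraction. It is also invariant under right translations and monotone on nonnegative functions. Since $1_{\Omega''}$ is dominated by a finite sum of multiples of right translates of $\psi$, we get $\gamma_t(\xi,\Omega)\le C_\Omega I_t$. Stopping at the first entrance to $\Omega$ gives
\[
\mathcal R_t1_\Omega\le\sup_\xi\gamma_t(\xi,\Omega\Omega^{-1}),
\]
which proves the first inequality of \eqref{potential}.

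Conversely, $I_t\le C\int\gamma_t(\xi,\Omega)\,d\nu^-$ for $\Omega=(\operatorname{supp}\psi)(\operatorname{supp}\psi)^{-1}$. By \eqref{harnack}, $I_t\le C\gamma_t(\xi,\Omega')$ for every $\xi$. The second inequality follows with $\Omega_0=(\Omega')^{-1}\operatorname{supp}\psi$.

\emph{Step 2: almost invariance under stable holonomy.} We claim that
\begin{equation}\label{almost}
\iiint\|u_t(\xi',\cdot)-u_t(\xi,U_y(\xi,\xi')\,\cdot)\|_*^2\,d\nu^-(\xi)\,d\nu^-(\xi')\,d\nu^+(y)\longrightarrow0 .
\end{equation}
Write $U_y=U_y(\xi,\xi')$, and let $\w$ consist of the first $k$ words of $y$. We compare successively
\[
u_t(\xi',h),\quad u_t(\xi'\w,B_\w(\xi')h),\quad u_t(\xi\w,B_\w(\xi)U_yh),\quad u_t(\xi,U_yh).
\]
By stationarity, \eqref{gibbs} and invariance of Haar measure, the first and third differences have norm at most $Ck\,\mathcal E_t^{1/2}$ in $L^2(\nu^-\times\nu^-\times\nu^+\times dh)$.

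By \eqref{basic}, the two middle terms are
\begin{gather*}
I_t^{-1}\sum_nt^n\sum_{\vv\in\cW^n}p_\vv(\xi'\w)\,\psi\big(B_{\w\vv}(\xi)U_{\w\vv y^0}h\big),\\
I_t^{-1}\sum_nt^n\sum_{\vv\in\cW^n}p_\vv(\xi\w)\,\psi\big(B_{\w\vv}(\xi)U_yh\big).
\end{gather*}
The probabilities differ by a factor $1+O(\beta^k)$. The arguments of $\psi$ differ by \emph{right} multiplication by $h^{-1}U_y^{-1}U_{\w\vv y^0}h$. By \eqref{Ubounds} this matrix is within $C\beta^k\kappa(h)$ of $I$, however large $B_{\w\vv}(\xi)$ may be. There is a compact $\Omega$ such that $|\psi(gg')-\psi(g)|\le C\|g'-I\|1_\Omega(g)$ whenever $\|g'-I\|\le\frac12$. So \eqref{potential} bounds the middle difference pointwise by $C\beta^k\kappa(h)$. When this quantity is not small, the same bound follows from the boundedness of $u_t$.

On the region $2^j\le L(h)<2^{j+1}$, $j\ge0$, take $k=k_0+J2^j$. Since $\kappa\le e^{2L}$, we can fix $J$ so large that $\beta^{JL/2}\kappa\in L^2(G')$. The integral in \eqref{almost} is then at most
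\[
C\mathcal E_t\sum_{j\ge0}(k_0+J2^j)^22^{-4j}+C\beta^{2k_0}.
\]
Letting $t\to1$ and then $k_0\to\infty$ proves the claim.

\emph{Step 3: the group $\Lambda$.} Choose $t_i\to1$ so that the quantities in \eqref{energy} and \eqref{almost} are summable. On $X^-\times H$, write $(\xi,g)\sim(\xi',g')$ if
\[
\|u_{t_i}(\xi,g\,\cdot)-u_{t_i}(\xi',g'\,\cdot)\|_*\to0 .
\]
This is an equivalence relation, invariant under right multiplication by $H$. For a.e.\ $(\xi,\xi',y)$ and all $w$,
\[
(\xi,I)\sim(\xi w,B(\xi w)),\qquad(\xi',I)\sim(\xi,U_y(\xi,\xi')).
\]
Fix a typical pair $(\xi^*,y^*)$ and put $\chi(\xi)=U_{y^*}(\xi^*,\xi)$. The set $\Lambda$ of $s\in H$ with $(\xi^*,s)\sim(\xi^*,I)$ is a group. For a.e.\ $(\xi,y)$ and all $w$ it contains
\[
U_y(\xi^*,\xi)\chi(\xi)^{-1}\qquad\text{and}\qquad\chi(\xi w)B(\xi w)\chi(\xi)^{-1}.
\]
By continuity its closure contains these elements for all $\xi$, $y$ and $w$. Taking $y=y^0$ shows that $\chi(\xi)\in\overline\Lambda$, and then $B(\xi w)\in\overline\Lambda$. So $\Lambda$ is dense in $H$, and $\varphi_i=u_{t_i}(\xi^*,\cdot)$ has the required properties.
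\end{proof}

The next lemma is a weighted form of the finite energy flow criterion for transience \cite{Ly}.

\begin{lem}\label{flows}
Let $\Lambda$ be as in Proposition \ref{comparison}. Neither of the following is possible.
\begin{enumerate}[(a)]
\item There are $s,s'\in\Lambda$ and a neighborhood $\mathcal O$ of $I$ in $G'$ such that $\pi(g^{-1}g')\notin\mathcal O$ for all distinct positive words $g,g'$ in $s,s'$ of equal length.
\item There are a symmetric finitely supported probability measure $q$ on $\Lambda$ and $\e>0$ such that $\|\pi(g)\|\le Cn^C$ on the support of $q^{*n}$, and
\[
\sum_{j\ge n}q^{*j}(\pi^{-1}\Omega)=O(n^{-\e})\qquad\text{for each compact }\Omega\subset G' .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In case (a) let $q$ be uniform on $\{s,s'\}$. In both cases put
\[
\sigma_n=\sum_gq^{*n}(g)1_{\pi(g)\Omega_0}.
\]
We will prove that
\begin{equation}\label{hardy}
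|\langle\varphi,\sigma_0\rangle|\le C\max_{g\in\operatorname{supp}q}\|\nabla_g\varphi\|_*\qquad(\varphi\in L^2(G')),
\end{equation}
which contradicts Proposition \ref{comparison}.

In case (a), the $2^n$ sets $\pi(g)\Omega_0$ overlap with bounded multiplicity. So $\|\sigma_n\|_2\le C2^{-n/2}$, while $L\le C(n+1)$ on the support of $\sigma_n$. Now
\[
\langle\varphi,\sigma_0\rangle=-\sum_{n\ge0}\sum_gq(g)\langle\nabla_g\varphi,\sigma_n\rangle,
\]
and the Cauchy--Schwarz inequality gives \eqref{hardy}.

In case (b), symmetry gives $\langle\sigma_n,\sigma_m\rangle=\langle\sigma_0,\sigma_{n+m}\rangle\le Cq^{*(n+m)}(\pi^{-1}(\Omega_0\Omega_0^{-1}))$. In particular $\sigma_n\to0$ in $L^2$. Let $n_j=2^j-1$ and $v_j=\sum_{n_j\le n<n_{j+1}}\sigma_n$. Then
\[
\tfrac12\sum_gq(g)\langle\nabla_g\varphi,\nabla_gv_j\rangle=\langle\varphi,\sigma_{n_j}-\sigma_{n_{j+1}}\rangle .
\]
Taking $\varphi=v_j$ gives $\sum_gq(g)\|\nabla_gv_j\|_2^2\le2\langle v_j,\sigma_{n_j}\rangle\le C2^{-\e j}$. On the support of $\nabla_gv_j$ we have $L\le C(j+1)$. Sum the displayed identity over $j$ and apply the Cauchy--Schwarz inequality. Since $\sum_j(j+1)^22^{-\e j/2}<\infty$, we obtain \eqref{hardy}.
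\end{proof}

To apply (b) we need a quantitative form of the classical transience of random walks on motion groups.

\begin{lem}\label{motions}
Let a group $\Lambda$ act isometrically on a Euclidean space $V$ with $\dim V\ge3$, and suppose that no proper affine subspace is invariant. Then there is a symmetric finitely supported probability measure $q$ on $\Lambda$ such that, for each $R>0$,
\[
\sum_{j\ge n}q^{*j}\{g:|g0|\le R\}=O(n^{-1/8}).
\]
\end{lem}

\begin{proof}
Invariance of an affine subspace is an algebraic condition. By Noetherianity, some finite symmetric subset of $\Lambda$ leaves no proper affine subspace invariant. Let $q$ be uniform on it, and write $gv=kv+b$ for a random element. By symmetry, $\E b$ is orthogonal to the common fixed space of the linear parts. That space is the kernel of the symmetric matrix $I-\E k$, so after moving the origin we have $\E b=0$.

For independent $g_i$ with law $q$, the sequence $g_1\cdots g_n0$ is then a martingale. By the mean ergodic theorem, its covariance divided by $n$ converges to the average of $\E(bb^T)$ over the compact group generated by the linear parts. The range of this limit is an invariant subspace containing every $b$, so the limit is nondegenerate. Use it to define the inner product, which keeps the action isometric. After replacing $q$ by a convolution power, $g^{-1}0$ is bounded and has mean zero, and the eigenvalues of its covariance matrix $\Theta$ are within a factor $1.1$ of each other.

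Since $|gv|=|v-g^{-1}0|$, Taylor's formula gives
\[
\E|gv|^{-1/2}-|v|^{-1/2}=-\tfrac14|v|^{-5/2}\Big(\operatorname{tr}\Theta-\frac52\frac{\langle\Theta v,v\rangle}{|v|^2}\Big)+O(|v|^{-7/2}).
\]
This is negative for $|v|\ge R$, once $R$ is large. So the chain $v_n=g_nv_{n-1}$, started at $v$, enters the ball of radius $R$ with probability at most $(R/|v|)^{1/2}$. Also $|v_n|^2-n\operatorname{tr}\Theta$ is a martingale, so the mean exit time from the ball of radius $R'\ge1$ is $O(R'^2)$.

With $R'=16R$, these two facts bound the expected number of visits to the ball of radius $R$, uniformly in the starting point. With $R'=n^{1/4}$, they show that the probability of a visit at or after time $n$ is $O(n^{-1/2}+n^{-1/8})$. The lemma follows by the strong Markov property.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{plane}
The group $H$ acts properly by isometries on $\R^2$.
\end{prop}

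\begin{proof}
Write $S=(\sK\ltimes\exp\fa)\ltimes\sU$ for the Zariski closure of $H$, as in \eqref{levi}.

We first show that $\fa$ centralizes $\sU$. If not, $\fa$ has a nonzero weight on $\sU/[\sU,\sU]$. Let $V$ be the corresponding weight space, viewed as a quotient. Let $S_0$ be the product of $\sU$ with the centralizer of $\fa$ in $\sL$. This is an algebraic subgroup of finite index in $S$. It acts algebraically on $V$ by similarities, including all translations and some nontrivial dilation.

Apply Proposition \ref{comparison} with $\pi$ the inclusion. Then $\Lambda\cap S_0$ is Zariski dense in $S_0$, so it contains a contraction of $V$ and has no common fixed point. By conjugating we find two contractions with different fixed points. High powers $s,s'$ of these map a closed ball $\Delta\subset V$ into disjoint subsets of $\Delta$. For distinct positive words $g,g'$ of equal length we then have $g^{-1}g'\Delta\cap\Delta=\emptyset$. So $g^{-1}g'$ avoids a fixed neighborhood of $I$, contrary to Lemma \ref{flows}(a).

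Thus $H$ lies in a closed group $\sK\ltimes\sN$ with $\sK$ compact and $\sN=\exp\fa\times\sU$ simply connected and nilpotent. Among all closed groups of this form that contain $H$, choose one with $\dim\sN$ minimal, and keep the notation. It acts isometrically on $V=\sN/[\sN,\sN]$.

The group $H$ leaves no proper affine subspace of $V$ invariant. Otherwise, after conjugating by an element of $\sN$, the subspace would be linear. We could then replace $\sN$ by its preimage and $\sK$ by its stabilizer, contrary to minimality. Dense subgroups of $H$ have the same property.

Suppose that $\dim V\ge3$. Let $\pi$ be the affine action on $V$, written as a linear action on $V\oplus\R$. Norms grow at most linearly with word length. So Lemma \ref{motions}, applied to the group $\Lambda$ associated with $\pi$, contradicts Lemma \ref{flows}(b).

Suppose that $\dim V=2$ and $\sN$ is not abelian. Then $\sN'=\sN/[\sN,[\sN,\sN]]$ is the three-dimensional Heisenberg group. The group $\sK\ltimes\sN$ acts on $\sN'$, affinely in exponential coordinates. Let $\pi$ be the resulting four-dimensional representation, and let $\Lambda$ be the associated group. Let $W\subseteq V$ be the span of the translations in the image of $\Lambda$ in $\Isom(V)$.

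We claim that $W=V$. If $W=0$, the orientation-preserving elements of the image are commuting rotations. They share a center, so $\Lambda$ has a bounded orbit and hence a fixed point. If $\dim W=1$, the linear parts preserve $W$ and form a finite group. Then $\Lambda$ acts on $V/W$ through a finite group and preserves an affine line. Both conclusions are impossible.

So there are $s,s'\in\Lambda$ acting on $V$ by independent translations. An element of the compact group $\sK$ that acts trivially on $V$ acts trivially on $\sN'$. Hence $\pi(s)$ and $\pi(s')$ are left translations of $\sN'$, and they generate a discrete Heisenberg group. On this group norms grow polynomially with word length. The $n$-step transition probabilities of simple random walk are $O(n^{-2})$ \cite{VSC}. Again this contradicts Lemma \ref{flows}(b).

Therefore $\sN=V$ is abelian of dimension at most two. The group $\sK\ltimes V$ acts properly by isometries on $V$, and hence on $\R^2=V\times\R^{2-\dim V}$. So does its closed subgroup $H$.
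\end{proof}

\begin{proof}[Proof of Theorem \ref{recurrence}]
Write a typical $x\in\Sigma$ as $T^jx'$, with $x'\in Y$ and $j\ge0$ minimal, and put $P(x)=A^{jN}(x')Q^-(x')$. Let
\[
A_0(x)=P(fx)^{-1}A(x)P(x).
\]
Then $A_0^N(x)=I$ unless $Tx\in Y$, in which case it is a value of $B$. The skew product of $A_0^N$ over $T$ on $\Sigma\times H$ is thus a tower over that of $B$. It is ergodic by Proposition \ref{ergodic}.

It remains to pass from $T$ to $f$. We have $A_0(Tx)A_0^N(x)=A_0^N(fx)A_0(x)$. So the map $(x,h)\mapsto HA_0(x)h\in H\backslash G$ is invariant under this skew product, and it equals a constant $H\gamma$ a.e. It follows that $A_0(x)\in H\gamma$ a.e.\ and that $\gamma H\gamma^{-1}\subseteq H$. Then $A_0^N(x)\in H\gamma^N$, so $\gamma^N\in H$, and consequently $\gamma$ normalizes $H$.

Hence $G_0=\bigcup_{i=0}^{N-1}H\gamma^i$ is a closed group in which $H$ has finite index, and $A_0$ takes values in $G_0$. The skew product of $A_0$ permutes the sets $\Sigma\times H\gamma^i$ cyclically, and its $N$th power is ergodic on each of them. So $A_0$ is ergodic in $G_0$, which is (a). Part (b) is Proposition \ref{plane}; a group acting properly by isometries on $\R^2$ has at most quadratic growth, and so does a finite extension of it.
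\end{proof}

\end{document}
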